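\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem*{definition}{Definition}
\def\Z{\mathbb{Z}}\def\R{\mathbb{R}}\def\N{\mathbb{N}}\def\GG{\mathbb{G}}
\def\G{\Gamma}\def\what{\widehat}\def\wti{\widetilde}\def\ol{\overline}
\def\sm{\setminus}
\def\AA{\mathcal{A}}\def\EE{\mathcal{E}}\def\QQ{\mathcal{Q}}\def\WW{\mathcal{W}}
\def\bb{\mathbf{b}}\def\ee{\mathbf{e}}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title{The subgroup growth spectrum of linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
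We show that there is no gap in the subgroup growth of finitely generated linear groups above Lubotzky's lower bound. To this end we realize the profinite completion of every recursively presented group as the congruence kernel of a finitely generated Zariski-dense subgroup of one fixed group $\SL_n(\Z)$.
\end{abstract}

\maketitle

\section{Introduction}

For a finitely generated group $\G$ let $s_k(\G)$ be the number of subgroups of index at most $k$. We use the following terminology from \cite{LS03}.

\begin{definition}
The group $\G$ has \emph{growth type $f$} if there are $a,b>0$ such that $s_k(\G)\leq f(k)^a$ for all large $k$ and $s_k(\G)\geq f(k)^b$ for infinitely many $k$.
\end{definition}

The fastest growth type is $k^k$, attained by non-abelian free groups. In 1995 Lubotzky~\cite{Lu95} found a gap at the other end: a finitely generated linear group either has polynomial subgroup growth, or it grows at least as fast as $k^{\log k/\log\log k}$. The latter is the growth type of $\SL_n(\Z)$ for $n\geq 3$. Segal~\cite{Se01} and Pyber~\cite{Py04} then proved that arbitrary finitely generated groups have essentially every growth type. Their groups are not linear, which leaves the following problem. (See \cite{LS03} for background on the growth spectrum of restricted classes of groups.)

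\begin{problem}
Which growth types occur among finitely generated linear groups? Is there a second gap above $k^{\log k/\log\log k}$?
\end{problem}

We know of no finitely generated group of integer matrices whose growth has been shown to lie strictly between Lubotzky's bound and exponential growth. Our answer is as follows.

\begin{theorem}\label{thm:growth}
There is an $n$ with the following property. Let $g\colon\N\to\N$ be a computable non-decreasing function such that
\[ c\,\frac{\log k}{\log\log k}\,\leq\, g(k)\,\leq\, k\]
for some $c>0$ and all large $k$. Then $\SL_n(\Z)$ has a finitely generated Zariski-dense subgroup of growth type $k^{g(k)}$.
\end{theorem}

For example, the types $k^{(\log k)^\alpha}$ and $2^{k^{1/\alpha}}$ occur for every rational $\alpha\geq 1$. Neither bound on $g$ can be relaxed. Some hypothesis like computability is also needed, since there are only countably many finitely generated linear groups.

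The \emph{congruence kernel} of a subgroup $H\subset\SL_n(\Z)$ is the kernel of the map $\what{H}\to\SL_n(\what{\Z})$, where $\what H$ is the profinite completion. Theorem~\ref{thm:growth} rests on the fact that this kernel can be prescribed.

\begin{theorem}\label{thm:kernel}
There is an $n_0$ with the following property. For every $n\geq n_0$ and every finitely generated recursively presented group $\Lambda$ there are a finitely generated subgroup $H\subset\SL_n(\Z)$ and an epimorphism $H\to\Lambda$ which, together with the inclusion, induce an isomorphism
\[ \what{H}\,\cong\,\SL_n(\what{\Z})\times\what{\Lambda}.\]
\end{theorem}

Such an $H$ is Zariski-dense, because it maps onto $\SL_n(\Z/p)$ for every prime $p$. So, for instance, every finite group is the congruence kernel of a finitely generated Zariski-dense subgroup of $\SL_n(\Z)$. We make no attempt to estimate $n_0$.

The closest earlier results come from the study of Grothendieck pairs, begun by Platonov--Tavgen~\cite{PT86}. Bass--Lubotzky~\cite{BL00} found non-arithmetic superrigid subgroups of products of rank one lattices. The subgroup growth of those groups depends on the unknown congruence kernels of the lattices. Bridson~\cite{Br24} showed that the completion of any finitely presented residually finite group is a retract of the completion of a free-by-free group. His groups map onto non-abelian free groups, so they have the fastest growth type.

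Our construction has a parallel in the method of Boileau--Friedl~\cite{BF17}. They compare a 3-manifold group with a profinitely equivalent subgroup by writing both over the same graph and matching vertex groups and edge groups one at a time. Their vertex groups are Grothendieck rigid, and so the subgroup is the whole group. We also work over a graph but use vertex groups which are far from rigid. We assemble $\SL_n(\Z)\times\Lambda$ from vertex and edge groups along a finite graph, and we replace each of them by a small dense subgroup. This does not change the finite quotients. A ping-pong argument shows that the new group projects injectively to $\SL_n(\Z)$.

\subsection*{Conventions}
Logarithms are to base $2$. Word length is denoted by $|\cdot|$. A subgroup is \emph{dense} if it is dense in the profinite topology. ``Without finite quotients'' means without non-trivial finite quotients.

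\section{Preliminaries}

\subsection{Profinite equivalences}
We call a homomorphism $P\to A$ a \emph{profinite equivalence} if $\Hom(A,F)\to\Hom(P,F)$ is bijective for every finite group $F$. Such a map induces an isomorphism $\what P\to\what A$.

We call a group $Q$ \emph{invisible} if it is finitely presented, has no finite quotients and satisfies $H_2(Q;\Z)=0$. Throughout, $J$ denotes Higman's group~\cite{Hi51}. It is finitely presented, has no finite quotients and contains a non-abelian free group.

\begin{lemma}[\cite{PT86,BG04}]\label{lem:bg}
If $N$ is a finitely generated normal subgroup of $\G$ and $\G/N$ is invisible, then $N\to\G$ is a profinite equivalence.
\end{lemma}

The next lemma is a variant of the fibre product constructions in \cite{BG04,Br24}.

\begin{lemma}\label{lem:twist}
Let $A$ be finitely generated, let $\pi\colon A\to Q$ be a map to an invisible group, and let $\G^1$ be a normal subgroup of $A$ such that $\pi(\G^1)=Q$ and $N=\G^1\cap\ker\pi$ is finitely generated. Put $\ol A=A/\G^1$, and suppose that $S=\ol A\times J$ is embedded in $Q$. Let
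\[P=\{a\in A\mid \pi(a)\in S\text{ and the first coordinate of $\pi(a)$ is }\ol a\}.\]
Then $\pi$ induces an isomorphism $P/N\to S$, the group $P$ is finitely generated, and $P\to A$ is a profinite equivalence.
\end{lemma}

\begin{proof}
The map $A\to Q\times\ol A$ is onto with kernel $N$. This gives the first two statements, as well as $A=\G^1P$ and $(P\cap\G^1)/N\cong J$.

Let $f\colon P\to F$ be a map to a finite group. By Lemma~\ref{lem:bg} the restriction $f|_N$ extends uniquely to $f^1\colon\G^1\to F$. Uniqueness gives $f^1(p\gamma p^{-1})=f(p)f^1(\gamma)f(p)^{-1}$ for $p\in P$ and $\gamma\in\G^1$. Hence, on $P\cap\G^1$, the map $p\mapsto f^1(p)^{-1}f(p)$ takes values in the centralizer of $f^1(\G^1)$ and is a homomorphism. It factors through $J$, so it is trivial. Thus $\gamma p\mapsto f^1(\gamma)f(p)$ is a well-defined homomorphism on $A$, and it is the only extension of $f$.
\end{proof}

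\subsection{Two embedding lemmas}

\begin{lemma}\label{lem:envelope}
Every finitely generated, recursively presented, perfect group $R$ is an undistorted subgroup of an invisible group.
\end{lemma}

\begin{proof}
By Ol'shanskii~\cite{Ol97}, $R$ is undistorted in a finitely presented group $U$. As in \cite{BDH80}, let $U'$ be the double HNN extension of $U\times U$ in which $U\times 1$ is conjugated to $1\times U$ and to the diagonal. Let $\mathcal T\ni 1$ be a finite symmetric generating set of $U$. With respect to $\mathcal T\times\mathcal T$ these three subgroups are isometrically embedded copies of $U$. So $U\times 1$ is undistorted in $U'$ by Britton's lemma. Since $R$ is perfect, $H_2(R\times R)=H_2(R)\oplus H_2(R)$. Therefore each $c$ in the image of $H_2(R)\to H_2(U')$ satisfies $c=2c$, that is, $c=0$.

By Bridson~\cite{Br98}, $U'$ is undistorted in a finitely presented group $U''$ without finite quotients. The universal central extension $Q$ of $U''$ is invisible. Its restriction to $R$ splits, by the universal coefficient theorem. The resulting map $R\to Q$ is undistorted because its composition with $Q\to U''$ is.
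\end{proof}

Let $Y=Y_1\cup Y_2$ be the union of two copies of $J$, glued at the identity element $o$. For a group $\GG$ let $\WW(\GG)$ be the group of permutations of $\GG\times Y$, acting on the right, which commute with left multiplication by $\GG$. Each has the form $(h,y)\mapsto(h\,c(y),y')$, and we call the elements $c(y)$ its \emph{labels}. We identify $g\in\GG$ with the permutation which fixes $Y$, has label $g$ at $o$ and has trivial labels elsewhere. The following is a quantitative form of the wreath product embedding of \cite{NN59}.

\begin{lemma}\label{lem:slow}
Let $L$ be a group with a recursively enumerable presentation on generators $g_1,g_2,\dots$. Then $L$ embeds in a recursively presented quotient $L^+$ of $J*J*J*J$, with each $g_i$ given by a computable word, such that the following holds.

Let $\theta\colon L\to\GG$ be a homomorphism and let $O\ni 1$ be a symmetric subset of $\GG$. Suppose that each $\theta(g_i)$ is a product of $i$ commutators of elements of $O$. Then $\theta$ extends to a map $L^+\to\WW(\GG)$ under which all labels of elements of the four copies of $J$ lie in $O^2$.
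\end{lemma}

\begin{proof}
Fix $a\in J$ of infinite order, and write $a_1,a_1',a_2,a_2'$ for its copies in $F=J_1*J_1'*J_2*J_2'$. Put $\alpha_k=a_1^{2k}a_1'a_1^{-2k-1}$ and $\beta_k=a_2^{2k}a_2'a_2^{-2k-1}$. Divide $\N$ into consecutive intervals $I_i$ of length $i$. Let $L^+$ be the quotient of $L*F$ by the relations $g_i=\prod_{k\in I_i}[\alpha_k,\beta_k]$.

Suppose that $\theta(g_i)=\prod_{k\in I_i}[u_k,v_k]$ with $u_k,v_k\in O$. Define $f\colon Y_1\to O$ by $f(a^{2k})=u_k$ and $f=1$ elsewhere. Let $J_1$ and $J_1'$ act trivially over $Y\sm Y_1$, and over $Y_1$ by
\[(h,y)\mapsto(h,yj)\quad\text{and}\quad (h,y)\mapsto(h\,f(y)f(yj)^{-1},yj)\]
respectively. Treat $J_2$ and $J_2'$ in the same way, using $Y_2$ and the $v_k$. Then $\alpha_k$ fixes $Y$, has trivial labels outside $Y_1$, and has label $u_k$ at $o$. The analogous statement holds for $\beta_k$. Hence $[\alpha_k,\beta_k]$ acts as $[u_k,v_k]\in\GG$, and we obtain the extension.

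Finally take $\GG=O$ to be the unrestricted wreath product of $L$ with $\Z$, in which every element of $L$ is a commutator. This shows that $L\to L^+$ is injective.
\end{proof}

\subsection{Hyperbolic groups}
We need the following three results.

\begin{theorem}[{\cite[Chapter~V.9]{LS77}, \cite{MS17}}]\label{thm:sc}
Let $\G$ be the quotient of a free product of finitely many hyperbolic groups by finitely many relators, each with more than $6$ syllables, which satisfy $C'(1/6)$ over the free product. Then $\G$ is hyperbolic, the factors embed, and distinct factors intersect trivially. If all factors are finite or cyclic, then $\G$ is residually finite.
\end{theorem}

\begin{theorem}[\cite{Ag13,HW08,Mi06}]\label{thm:special}
Let a hyperbolic group $\G$ act properly and cocompactly on a CAT(0) cube complex $X$. Then every product of finitely many cosets of quasiconvex subgroups is closed in the profinite topology. Moreover, every sufficiently deep finite-index normal subgroup $\G^0$ acts freely, and $X/\G^0$ is $C$-special.
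\end{theorem}

We recall what $C$-specialness provides. Let $\Sigma$ be the set of hyperplanes of $X/\G^0$. Let $W$ be the right-angled Coxeter group on $\Sigma$ in which two generators commute when the hyperplanes cross. Hyperplanes of $X/\G^0$ do not cross themselves, and reading off the hyperplanes along edge paths embeds $X$ as a convex subcomplex of the Davis complex of $W$. In particular $\G^0$ is a quasiconvex subgroup of $W$.

A representation $\rho$ of $\G$ is \emph{Anosov} if the ratio of the two largest singular values of $\rho(\gamma)$ grows uniformly exponentially in $|\gamma|$.

\begin{theorem}[{\cite[Theorem~1.5]{DFWZ}}]\label{thm:dfwz}
Let $(W,\Sigma)$ be a right-angled Coxeter system. Consider a representation of $W$ by reflections in $\R^\Sigma$ whose roots form a basis and whose Cartan matrix has no vanishing principal minor. Then its restriction to any hyperbolic quasiconvex subgroup is Anosov.
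\end{theorem}

\begin{lemma}\label{lem:pingpong}
Let $\rho\colon\G\to\SL_n(\R)$ be an Anosov representation of a hyperbolic group. There is $\lambda>0$ such that for all $\kappa,C$ there is a $d$ with the following property. If $k\geq 1$, and $\gamma_1,\dots,\gamma_k\in\G$ and matrices $M_1,\dots,M_k$ satisfy
\[|\gamma_i|>d,\qquad |\gamma_i\gamma_{i+1}|\geq|\gamma_i|+|\gamma_{i+1}|-\kappa,\qquad \|M_i-\rho(\gamma_i)\|\leq C\,2^{\lambda|\gamma_i|},\]
then $M_1\cdots M_k\neq 1$.
\end{lemma}

\begin{proof}
Choose $\lambda$ such that $\|\rho(\gamma)\|\geq 2^{2\lambda|\gamma|}$ for all long $\gamma$. Let $u(\gamma)\otimes\xi(\gamma)$ be the leading term of the singular value decomposition of $\rho(\gamma)/\|\rho(\gamma)\|$. Then $M_i/\|\rho(\gamma_i)\|$ lies within $\eta$ of $u(\gamma_i)\otimes\xi(\gamma_i)$, where $\eta\to 0$ as $d\to\infty$.

By \cite{GGKW17,BPS19}, $\rho$ has transverse boundary maps. Moreover, the line of $u(\gamma)$ converges to the limit line of $\zeta$ when $\gamma\to\zeta\in\partial\G$, and $\ker\xi(\gamma)$ converges to the limit hyperplane of $\zeta$ when $\gamma^{-1}\to\zeta$. The bound $\kappa$ keeps $\gamma_i^{-1}$ and $\gamma_{i+1}$ away from a common boundary point. By compactness there is $\delta>0$ such that $|\xi(\gamma_i)(u(\gamma_{i+1}))|\geq\delta$ once $d$ is large.

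Now take $d$ so large that $\eta$ is much smaller than $\delta^2$. If $w$ is a unit vector with $|\xi(\gamma_i)(w)|\geq\delta/2$, then $\|M_iw\|\geq 2$, and the direction of $M_iw$ is within $\delta/2$ of $\pm u(\gamma_i)$. By induction $\|M_1\cdots M_k\|\geq 2^k$.
\end{proof}

\section{Proof of Theorem~\ref{thm:kernel}}

Since $\SL_n(\Z)$ has the congruence subgroup property \cite{BMS67}, it suffices to prove the following.

\begin{proposition}\label{prop:main}
There is an $n_0$ such that for all $n\geq n_0$ and all finitely generated recursively presented $\Lambda$, the group $\Delta=\SL_n(\Z)\times\Lambda$ has a finitely generated subgroup $H$ with the following properties:
\begin{enumerate}
\item $H\to\Delta$ is a profinite equivalence and $H\to\Lambda$ is onto,
\item $H\to\SL_n(\Z)$ is injective.
\end{enumerate}
\end{proposition}

We work over the complete bipartite graph with \emph{left} vertices $x',x'',x_j$ and \emph{right} vertices $y',y'',y_j$, where $1\leq j\leq 2\cdot 10^4$. The vertices $x_j,y_j$ and the edges between them are called \emph{ordinary}. The vertices $x',x''$ are called \emph{sources}. It is convenient to allow an \emph{empty edge} at each vertex, all of whose associated groups are trivial.

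Sections~\ref{section:universal} and~\ref{section:rips} depend on neither $n$ nor $\Lambda$.

\subsection{Universal vertex and edge groups}\label{section:universal}
A \emph{datum} consists of the following:
\begin{enumerate}
\item for each vertex $v$ a group $\ol A_v$, given by finitely many generators and a machine enumerating relators,
\item for each edge $e$ a non-trivial free group $D_e$ of finite rank, with homomorphisms $D_e\to\ol A_v$, given by words, for both ends $v$ of $e$.
\end{enumerate}
Enumerate the data by $m\in\N$ so that each datum occurs infinitely often. Fix a computable infinite free family in $J$, and divide it computably into infinite subfamilies indexed by the edges.

Put $S_{v,m}=\ol A_{v,m}\times J$. Embed $D_{e,m}$ in $S_{v,m}$ using the given map in the first coordinate and the subfamily of $e$ in the second. Distinct edges at $v$ then give subgroups with trivial intersection. Let
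\[L_v=\bigoplus_m S_{v,m},\qquad L_e=\bigoplus_m D_{e,m},\]
with generators listed in order of increasing $m$.

Let $Q_e=L_e^+$ be given by Lemma~\ref{lem:slow}. Let $R_v$ be obtained by amalgamating $L_v^+$ with $Q_e$ along $L_e$, for every edge $e$ at $v$. Then $R_v$ is finitely generated, recursively presented and perfect. By Lemma~\ref{lem:envelope} it is undistorted in an invisible group $Q_v$.

\begin{lemma}\label{lem:doublecosets}
Let $e,e'$ be possibly empty edges at $v$.
\begin{enumerate}
\item If $e\neq e'$, then $Q_e\cap Q_{e'}=1$.
\item For each $q\in Q_v$ there is at most one $m$ such that $q\in Q_e\,s\,Q_{e'}$ for some $s\in S_{v,m}\sm D_{e,m}D_{e',m}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Normal forms in $R_v$ give $Q_e\cap Q_{e'}=L_e\cap L_{e'}=1$ for $e\neq e'$. They also give $L_v\cap Q_esQ_{e'}=L_esL_{e'}$ for $s\in L_v$. If $s\in S_{v,m}$ and $s'\in S_{v,m'}$ lie in the same double coset and $m\neq m'$, then projecting to $S_{v,m}$ yields $s\in D_{e,m}D_{e',m}$.
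\end{proof}

\subsection{A hyperbolic group}\label{section:rips}
We now carry out the Rips construction~\cite{Ri82} at all vertices at once, using pentagons as in \cite{Wi98}.

For each edge $e$ let $\EE_e$ be a set of letters consisting of a finite generating set of $Q_e$ and $5000$ \emph{spare} letters. Let $E_e$ be the free group on $\EE_e$, and let $\pi_e\colon E_e\to Q_e$ be the epimorphism killing the spare letters. Take further letters $r_j$ for $1\leq j\leq 2\cdot 10^4$. Each vertex $v$ receives \emph{seeds} $a_1,\dots,a_{10^4}$ as follows.
\begin{enumerate}
\item The seeds of $x'$ are the $r_j$ with $j\leq 10^4$. The seeds of $x''$ are the remaining $r_j$.
\item For a right vertex $y$, the seeds of odd and of even index are the spare letters of the edges $x'y$ and $x''y$ respectively.
\item For $x_j$, they are the spare letters of $x_jy'$ and $x_jy''$ respectively.
\end{enumerate}
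We extend the list of seeds of $v$ by finitely many new letters $a_i$, enough for the choices below. We call all the $a_i$ the \emph{kernel letters} of $v$. Distinct vertices have disjoint sets of kernel letters.

Choose a finite presentation of $Q_v$ on a set $\QQ_v$ of new letters, with non-empty reduced relators of length at most $3$. We arrange that $1$ is represented by a letter $q_1$, and that $\pi_e(b)$ is represented by a letter $q_b$ for every $b\in\EE_e$ with $e$ at $v$. Let $\AA_v$ consist of $\QQ_v$, the kernel letters of $v$, and the sets $\EE_e$ for the edges at $v$.

The \emph{relators of $v$} are the following words, all of length $100$.
\begin{enumerate}
\item[(a)] The words $a_i\,a_{i-1}\,a_{i-4}\,a_{i-9}\cdots a_{i-99^2}$ for $i>10^4$.
\item[(b)] The words $u\,\omega_u$. Here $u$ runs through the relators of $Q_v$, the words $qaq^{-1}$ and $q^{-1}aq$ with $q\in\QQ_v$ and $a$ a seed of $v$, and the words $q_b^{-1}bq_1$ with $b$ a letter of an edge at $v$ that is not a seed of $v$. The word $\omega_u$ has the form $a_i\,a_{i+199}\,a_{i+398}\cdots$, and different $\omega_u$ use disjoint sets of letters.
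\end{enumerate}
In (a) the differences of cyclically consecutive indices are $1,3,\dots,197$ and $9801$. Thus we have the following property.
\begin{enumerate}
\item[$(*)$] If two cyclically adjacent letters of a relator of $v$ both lie outside $\QQ_v$, then they are kernel letters of $v$ with indices of opposite parity, and they are adjacent nowhere else.
\end{enumerate}

Let $\G$ be generated by all the letters, subject to the relators of all vertices and to
\[ r_j^2=1,\qquad [r_j,b]=1\quad\text{for } b\in\AA_{y_j}.\]
Let $\G_v$ be generated by $\AA_v$, subject to those of these relations which involve only $\AA_v$.

If $r_j$ is a seed of the source $v$, we call $e=vy_j$ the \emph{$r_j$-edge} and put $\wti E_{v,e}=E_e\times\langle r_j\rangle$. In all other cases we put $\wti E_{v,e}=E_e$.

By (a), the subgroup of $\G_v$ generated by the seeds contains all kernel letters. By (b) it is normal, with quotient $Q_v$. So there is an epimorphism
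\[\pi_v\colon\G_v\to Q_v\]
which extends each $\pi_e$ and whose kernel is generated by the seeds.

\begin{lemma}\label{lem:cube}
The group $\G$ acts properly and cocompactly on a CAT(0) cube complex $X$ with base vertex $1$. Each $\G_v$ embeds in $\G$ and acts cocompactly on a convex subcomplex $X_v\ni 1$. Moreover:
\begin{enumerate}
\item If $v,w$ are joined by an edge $e$, then $E_e$ embeds and $\G_v\cap\G_w=E_e$. If $v\neq w$ are not adjacent, then $X_v\cap X_w=\{1\}$.
\item $X$ contains a product $X_{y_j}\times[0,1]$ whose two ends are exchanged by $r_j$, via $(z,0)\leftrightarrow(z,1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
All relations have even length, so $r_j\neq 1$. Take the Cayley graph of $\G$, with a single edge between $\gamma$ and $\gamma r_j$.

Arrange five $10\times 10$ square grids around a vertex. This gives a pentagon of perimeter $100$, with five right-angled corners and $95$ flat corners. Attach such a pentagon for each $\gamma\in\G$ and each relator (a) or (b), in such a way that every right-angled corner lies between two kernel letters.

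Let $Z_j$ be the union of the edges labelled by $\AA_{y_j}$ and the pentagons of $y_j$. Right multiplication by $r_j$ is a free involution of $Z_j$. Attach $Z_j\times[0,1]$ modulo $(z,t)\sim(zr_j,1-t)$, identifying the segments over elements of $\G$ with the edges labelled $r_j$. The result $X$ is simply connected, and $\G$ acts on it properly and cocompactly.

The link of an interior vertex of a pentagon is a cycle of length $4$ or $5$, or the cone on such a cycle. Now consider the link of $1$ before the products are attached. A right-angled corner contributes an edge between two half-edges, and a flat corner contributes a path of length two. By $(*)$ the right-angled corners form a simple bipartite graph, and no flat corner has the same ends as a right-angled one. So this link is a simple graph without triangles.

The $j$-th product adds a cone with apex $r_j$ over the full subgraph coming from $Z_j$. These subgraphs are pairwise disjoint. Every other neighbour of $r_j$ is a kernel letter of a source $v$, or the midpoint of a corner joining $r_j$ to such a letter or to a letter of $\QQ_v$. It neither lies in the subgraph coming from $Z_j$ nor is adjacent to it. Hence all links are flag, and $X$ is CAT(0).

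Let $X_v$ be the component containing $1$ of the union of the edges and $2$-cells given by the generators and relations of $\G_v$. Two letters from the same set $\EE_e$ never form a right-angled corner. It follows that the links of $X_v$ are full subcomplexes of the links of $X$. So $X_v$ is convex, and in particular simply connected, which shows that $\G_v$ embeds. For $v\neq w$ the intersection $X_v\cap X_w$ is a convex subgraph whose edges are labelled by $\AA_v\cap\AA_w$. This gives (1). Statement (2) holds because $r_j$ commutes with $\G_{y_j}$.
\end{proof}

Call a quotient of $\G$ \emph{faithful on letters} if the letters are non-trivial in it and distinct letters are neither equal nor mutually inverse. The group $\G$ has this property, since the $1$-skeleton of $X$ is simplicial.

\begin{lemma}\label{lem:hyperbolic}
\begin{enumerate}
\item The group $\G$ is hyperbolic.
\item Let $\G/\G^1$ be a finite quotient which is faithful on letters. Then each $\G_v$ has a finite-index normal subgroup $\G_v^1\subset\G^1$ such that $\G_v^1\cap\wti E_{v,e}=\G^1\cap\wti E_{v,e}$ for all $e$, and such that the images of the groups $\wti E_{v,e}$ in $\G_v/\G_v^1$ have pairwise trivial intersections.
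\end{enumerate}
\end{lemma}

\begin{proof}
We apply Theorem~\ref{thm:sc} three times. Each time, the letters of $\QQ_v$ generate their own free factors, adjacent kernel letters lie in different factors, and the letters remain non-trivial and distinct up to inversion. So a relator of $v$ has at least $98$ syllables. A subword with $8$ syllables contains two adjacent kernel letters as complete syllables, so by $(*)$ it is not a piece. Thus $C'(1/6)$ holds.

First, for a right vertex $y$, the group $\G_y$ is such a quotient of a free group. Hence it is hyperbolic.

Second, form the free product of $\G_{y'}$, $\G_{y''}$, the groups $\G_{y_j}\times\langle r_j\rangle$, and infinite cyclic groups on the remaining letters. The group $\G$ is its quotient by the relators of the left vertices. This proves (1).

Third, consider the quotient of $\G_v$ by the normal closure of the groups $\G^1\cap\wti E_{v,e}$. It is obtained by imposing the relators of $v$ on a free product of the finite groups $\wti E_{v,e}/(\G^1\cap\wti E_{v,e})$ and infinite cyclic groups. So it has a finite quotient in which the finite factors embed with pairwise trivial intersections. Intersecting the kernel in $\G_v$ with $\G^1$ gives $\G_v^1$.
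\end{proof}

\subsection{A representation}\label{section:rep}
Let $v\neq w$ be non-adjacent, and consider the set of $\gamma\in\G$ such that some hyperplane crosses both $X_v$ and $\gamma X_w$. It is a finite union of sets $\G_v\operatorname{Stab}(\mathfrak h)\gamma_0\G_w$, with $\mathfrak h$ a hyperplane. Hence it is closed, by Theorem~\ref{thm:special}. It does not contain $1$, since a hyperplane crossing two intersecting convex subcomplexes crosses their intersection.

We can therefore choose $\G^0$ as in Theorem~\ref{thm:special} which avoids all these sets and consists of elements of even length. Let $\Sigma$ and $W$ be as described after that theorem. Let $\Sigma_v\subset\Sigma$ be the set of hyperplanes crossing the image of $X_v$. By our choice, each $s\in\Sigma$ lies in $\Sigma_v$ for at most one left and one right vertex.

Put $\nu=|\Sigma|^2+1$ and $n_0=2\nu$, and let $n\geq n_0$. Name the first $\nu$ basis vectors of $\Z^n$ as $\ee_{st}$, for $s,t\in\Sigma$, and $\ee_*$. Put $c_{ss}=2$. For $s\neq t$ put $c_{st}=0$ if $s$ and $t$ commute, and $c_{st}=-3$ otherwise. Define
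\[\bb_t=\sum_s\ee_{st},\qquad \varphi_s=\sum_t c_{st}\,\ee_{st}^*,\qquad\text{so that}\quad\varphi_s(\bb_t)=c_{st}.\]
Let $W$ act on $\Z^n$ by $s(u)=u-\varphi_s(u)\bb_s$. No principal minor of $(c_{st})$ vanishes, as one sees modulo $3$. So for every $T\subset\Sigma$ we have $\R^n=B_T\oplus B_T^\perp$, where $B_T$ is spanned by the $\bb_t$ with $t\in T$ and $B_T^\perp=\bigcap_{t\in T}\ker\varphi_t$. We abbreviate $B_v=B_{\Sigma_v}$.

For $\gamma\in\G$ let $w_\gamma\in W$ be read along an edge path from $1$ to $\gamma$. Let $\gamma_*$ be the induced permutation of $\Sigma$, acting on $\Z^n$ by permuting the $\ee_{st}$. Since $w_{\gamma\gamma'}=w_\gamma\,\gamma_*(w_{\gamma'})$, the map $\gamma\mapsto w_\gamma\gamma_*$ is a representation. Multiplying $\ee_*$ by its determinant, we obtain
\[\rho\colon\G\to\SL_n(\Z).\]
On $\G^0$ we have $\rho(\gamma)=w_\gamma$. This is the sum of a reflection representation on $B_\Sigma$ and a trivial representation. By Theorem~\ref{thm:dfwz}, $\rho$ is Anosov on $\G^0$, and hence on $\G$.

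The group $\rho(\G_v)$ preserves $B_v$ and $B_v^\perp$, and $\rho(\G_v\cap\G^0)$ acts trivially on $B_v^\perp$. Let $Z(v)\cong\SL(B_v^\perp)$ be the subgroup of $\SL_n(\R)$ fixing $\bb_s$ and $\varphi_s$ for all $s\in\Sigma_v$. It commutes with $\rho(\G_v\cap\G^0)$. For an edge $e=vw$ put $Z(e)=Z(v)\cap Z(w)$. This is the special linear group of $B^\perp_{\Sigma_v\cup\Sigma_w}$.

Call a matrix \emph{small} if it lies in the copy of $\SL_4(\Z)$ on some four coordinates. For ordinary $v$ and $e$, let $G_v$ and $G_e$ be generated by the small matrices in $Z(v)$ and $Z(e)$ respectively. Each is generated by finitely many arithmetic groups, so it is finitely generated \cite{BHC62}. An element of $\rho(\G_v)$ conjugates $Z(v)$ in the same way as a signed permutation matrix. Hence $\rho(\G_v)$ normalizes $G_v$.

We say that $v$ \emph{uses} the coordinate $\ee_{st}$ if $s$ or $t$ lies in $\Sigma_v$. Any four coordinates are used by at most eight vertices on each side. A small matrix on coordinates not used by $v$ lies in $Z(v)$.

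\begin{lemma}\label{lem:reflection}
We have $\rho(r_j)\in G_{y_j}$.
\end{lemma}

\begin{proof}
Write $v=y_j$. By Lemma~\ref{lem:cube}(2), the generator $w_{r_j}$ is distinct from, and commutes with, each $t\in\Sigma_v$. By the same lemma $(r_j)_*$ fixes each such $t$. So $\rho(r_j)\in Z(v)$.

Let $g$ be the upper left $\nu\times\nu$ block of $\rho(r_j)$. The image of $g-1$ lies in the lattice $B_v^\perp\cap\Z^\nu$. Choosing a basis of this lattice, we write $g=1+UV$ with integer $\nu\times\nu$ matrices, where the columns of $U$ lie in $B_v^\perp$ and the rows of $V$ vanish on $B_v$. On the first $2\nu$ coordinates we have the standard identity
\[\begin{pmatrix}1&U\\0&1\end{pmatrix}\begin{pmatrix}1&0\\V&1\end{pmatrix}=\begin{pmatrix}1&0\\Vg^{-1}&1\end{pmatrix}\begin{pmatrix}g&0\\0&h\end{pmatrix}\begin{pmatrix}1&g^{-1}U\\0&1\end{pmatrix},\]
where $h=1-Vg^{-1}U\in\SL_\nu(\Z)$.

The matrix $\operatorname{diag}(1,h)$ is a product of elementary matrices on unused coordinates, so it lies in $G_v$. The $\varphi_s$ have disjoint supports, and each has one coefficient $2$ and all others $0$ or $-3$. So $B_v^\perp\cap\Z^\nu$ is generated by vectors with at most two non-zero entries. The same holds for the integer covectors vanishing on $B_v$. Hence the four unipotent matrices are products of small transvections in $Z(v)$. It follows that $\operatorname{diag}(g,1)\in G_v$.
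\end{proof}

\subsection{Proof of Proposition~\ref{prop:main} - assembling $\Delta$}
We define vertex groups and edge groups by
\[A_v=\begin{cases}(G_v\rtimes\G_v)\times\Lambda&\text{if $v$ is ordinary,}\\ \G_v&\text{otherwise,}\end{cases}\]
\[C_e=\begin{cases}G_e\times(E_e\cap\G^0)\times\Lambda&\text{if $e$ is ordinary,}\\ E_e\times\langle r_j\rangle&\text{if $e$ is the $r_j$-edge,}\\ E_e&\text{otherwise.}\end{cases}\]
The representation $\rho$ gives maps $\iota_v\colon A_v\to\Delta$. The maps $C_e\to A_v$ are the evident inclusions, with one exception: at the end $y_j$ of the $r_j$-edge we send $r_j$ to the matrix $\rho(r_j)\in G_{y_j}$. For each edge, the two resulting maps $C_e\to\Delta$ agree.

We call the image of $a\in A_v$ in $\G_v$ its \emph{shadow}, and we extend $\pi_v$ to $A_v$ through the shadow. We extend $\pi_e$ to $C_e$ by killing $G_e$, $\Lambda$ and $r_j$. Then $\pi_v$ restricts to $\pi_e$ at both ends of $e$.

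\begin{proposition}\label{prop:assemble}
Let $F$ be finite, and let $f_v\colon A_v\to F$ be homomorphisms which agree on all the $C_e$. Then there is a unique $f\colon\Delta\to F$ with $f_v=f\circ\iota_v$ for all $v$.
\end{proposition}

\begin{proof}
The maps $f_v|_\Lambda$ for ordinary $v$ coincide, and they define $f$ on $\Lambda$. For an elementary matrix $g$ put $f(g)=f_v(g)$, where $v$ is an ordinary vertex using neither of its two coordinates. These vertices span a connected subgraph, and $g\in G_e$ for each edge of that subgraph. So $f(g)$ is well-defined, and it commutes with $f(\Lambda)$.

The group $\SL_n(\Z)$ has a presentation on the elementary matrices in which each relation involves at most four coordinates \cite[Corollary~10.3]{Mi71}. Each relation therefore holds in some $G_v$. Thus $f$ extends to $\Delta$, and it is clearly the only candidate.

Let $g\in Z(v)$ be small, with $v$ ordinary. Choose an ordinary neighbour $w$ of $v$ which uses none of the four coordinates of $g$. Then $g\in G_{vw}$, so $f_v(g)=f_w(g)=f(g)$. Hence $f_v=f$ on $G_v$.

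It remains to show that $f_v=f\circ\rho$ on $\G_v$. The seeds generate $\ker(\pi_v|_{\G_v})$, which is dense in $\G_v$ because $Q_v$ has no finite quotients. So it suffices to check the seeds. For a source $v$, the $r_j$-edge gives
\[f_v(r_j)=f_{y_j}(\rho(r_j))=f(\rho(r_j)).\]
The seeds of a right vertex lie in edge groups shared with the sources. The seeds of $x_j$ lie in edge groups shared with $y'$ and $y''$. This settles all vertices in turn.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:main} - replacing the vertex and edge groups}
Fix a number $d$, to be specified in Section~\ref{section:injective}. By Theorem~\ref{thm:special} there is a finite-index normal subgroup $\G^1\subset\G^0$ of $\G$ with the following properties:
\begin{enumerate}
\item $\G/\G^1$ is faithful on letters,
\item $\G^1\cap\wti E_{v,e}\subset E_e$ for all $v$ and $e$,
\item for all possibly empty edges $e,e'$ at a vertex $v$, every element of $\wti E_{v,e}\wti E_{v,e'}\G^1$ of length at most $d$ lies in $\wti E_{v,e}\wti E_{v,e'}$.
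\end{enumerate}
Let $\G_v^1$ be given by Lemma~\ref{lem:hyperbolic}(2). It is normal in $A_v$, since it commutes with $G_v$ and $\Lambda$. Put
\[\ol A_v=A_v/\G_v^1,\qquad\ol C_e=C_e/(E_e\cap\G^1).\]
These groups are finitely generated and recursively presented. Choose epimorphisms $D_e\to\ol C_e$ from free groups of finite rank. Composing with the maps $\ol C_e\to\ol A_v$, we obtain a datum.

Let $m$ be a large index of this datum. It gives embeddings $S_v=\ol A_v\times J\subset Q_v$ and $D_e\subset Q_e$. By Lemma~\ref{lem:doublecosets}(2), all large $m$ have the following property:
\begin{equation}\label{eq:far}
\text{if }\gamma\in\G_v,\ |\gamma|\leq d,\ s\in S_v\text{ and }\pi_v(\gamma)\in Q_e\,s\,Q_{e'},\text{ then }s\in D_eD_{e'}.
\end{equation}

Since $Q_v$ has no finite quotients, $\pi_v(\G_v^1)=Q_v$. The group $N_v=\G_v^1\cap\ker\pi_v$ has finite index in the group generated by the seeds, so it is finitely generated. Let $P_v\subset A_v$ be given by Lemma~\ref{lem:twist}. Similarly let
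\[P_e=\{c\in C_e\mid\pi_e(c)\in D_e\text{ and }\pi_e(c)\text{ maps to }\ol c\in\ol C_e\}.\]
Then $P_e$ maps into $P_v$ at both ends of $e$. Since $\pi_e(E_e\cap\G^1)=Q_e$, the group $P_e$ maps onto $D_e$ and onto $\ol C_e$. It contains $E_e\cap\G^1\cap\ker\pi_e$, which is dense in $E_e\cap\G^1$. Hence $P_e$ is dense in $C_e$.

Let $H\subset\Delta$ be generated by the groups $\iota_v(P_v)$. It is finitely generated. It maps onto $\Lambda$, because $P_v$ maps onto $\ol A_v$.

Let $f\colon H\to F$ be a map to a finite group. By Lemma~\ref{lem:twist} each $f\circ\iota_v|_{P_v}$ extends uniquely to $A_v$. The extensions agree on each $P_e$, and hence on each $C_e$. By Proposition~\ref{prop:assemble}, $f$ extends uniquely to $\Delta$. This proves Proposition~\ref{prop:main}(1).

\begin{lemma}\label{lem:long}
Let $e,e'$ be possibly empty edges at $v$, and let $p\in P_v\sm P_eP_{e'}$ have shadow $\delta$. Then every element of $\wti E_{v,e}\,\delta\,\wti E_{v,e'}$ has length greater than $d$.
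\end{lemma}

\begin{proof}
Suppose that an element $\gamma$ of this double coset has length at most $d$. By \eqref{eq:far} we have $\pi_v(p)\in D_eD_{e'}$. After multiplying $p$ by elements of $P_e$ and $P_{e'}$ we may assume that $\pi_v(p)=1$, so that $p=\delta\in N_v$.

Property (3) now shows that $\gamma$, and hence $\delta$, lies in $\wti E_{v,e}\wti E_{v,e'}$. Write $\delta=uu'$ accordingly, with $u'=1$ if $e=e'$. If $e\neq e'$, then $\pi_v(u)=\pi_v(u')=1$ by Lemma~\ref{lem:doublecosets}(1), and $u,u'\in\G_v^1$ by Lemma~\ref{lem:hyperbolic}(2). So in both cases $u,u'\in N_v$. By property (2) we get $u\in P_e$ and $u'\in P_{e'}$, a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:main} - injectivity}\label{section:injective}
It remains to choose $d$ and $m$ so that $H\to\SL_n(\Z)$ is injective. We first compare the matrices coming from $P_v$ with their shadows.

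Define $\tau_v\colon A_v\to\SL_{n+1}(\R)$ as follows. The matrix $\tau_v(a)$ is the identity on $B_v$, agrees with the matrix of $\iota_v(a)$ on $B_v^\perp$, and acts on one extra coordinate by the sign which makes the determinant $1$. The map $\tau_v$ factors through $\ol A_v$.

If $e$ is ordinary, then $\tau_v|_{C_e}$ is the projection to $G_e$, at both ends of $e$. In this case put $\GG_{v,e}=Z(e)$. Otherwise $\tau_v(C_e)$ is finite, and we let $\GG_{v,e}$ be a conjugate of $\SO(n+1)$ containing it. These groups depend on neither $d$ nor $m$.

Let $\lambda$ be the constant of Lemma~\ref{lem:pingpong} for $\rho$. The group $\G_v$ is undistorted in $\G$, and $R_v$ is undistorted in $Q_v$. So there is $C_1$ such that $|\pi_v(\gamma)|_{R_v}\leq C_1|\gamma|$ whenever $\gamma\in\G_v$ and $\pi_v(\gamma)\in R_v$. Here $R_v$ carries the generators coming from its copies of $J$. Put
\[O=\{g\in\SL_{n+1}(\R)\mid\|g\|,\|g^{-1}\|\leq 2^{\lambda/(2C_1)}\}.\]

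\begin{lemma}\label{lem:gauge}
If $m$ is large, there are functions $\vartheta_e\colon E_e\to Z(e)$ for the ordinary edges with the following property, where we put $\vartheta_e=1$ for all other edges. Let $p\in P_v$ have shadow $\delta$. Let $e,e'$ be possibly empty edges at $v$, let $u\in E_e$ and $u'\in E_{e'}$, and put $\gamma=u^{-1}\delta u'$. Then
\[\|\vartheta_e(u)^{-1}\,\tau_v(p)\,\vartheta_{e'}(u')\|\leq C_2\,2^{\lambda|\gamma|},\]
where $C_2$ is independent of $d$ and $m$.
\end{lemma}

\begin{proof}
Consider the composition
\[\theta_v\colon L_v\to S_{v,m}\to\ol A_v\xrightarrow{\ \tau_v\ }\SL_{n+1}(\R).\]
It maps $L_e$ into $\GG_{v,e}$. Each of the groups $\SL_{n+1}(\R)$ and $\GG_{v,e}$ is generated by commutators of those of its elements which lie in $O$, as one sees from short transvections and short rotations. The generators of $S_{v,m}$ and $D_{e,m}$ have images independent of $m$, while their positions in the lists of generators tend to infinity with $m$. All other generators are killed. So for large $m$, Lemma~\ref{lem:slow} applies to $\theta_v$ and to $\theta_v|_{L_e}\colon L_e\to\GG_{v,e}$. For an ordinary edge we choose the same extension to $Q_e$ at both ends.

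The extensions agree on the $L_e$, so they define a map $R_v\to\WW(\SL_{n+1}(\R))$. Let $\vartheta(q)$ be the label of $q\in R_v$ at $o$. Then $\vartheta(Q_e)\subset\GG_{v,e}$, and
\[\vartheta(sq)=\theta_v(s)\vartheta(q)\ \text{ for }s\in L_v,\qquad\vartheta(q)^{-1}\vartheta(qq')\in O^{2|q'|}.\]
We have $\tau_v(p)=\theta_v(\pi_v(\delta))$ and $\delta u'=u\gamma$. Therefore
\[\vartheta(\pi_vu)^{-1}\,\tau_v(p)\,\vartheta(\pi_vu')=\vartheta(\pi_vu)^{-1}\,\vartheta(\pi_vu\cdot\pi_v\gamma),\]
and this matrix has norm at most $2^{\lambda|\gamma|}$. For an ordinary edge put $\vartheta_e=\vartheta\circ\pi_e$, which does not depend on the end of $e$. For the other edges the factor $\vartheta(\pi_vu)$ lies in a fixed compact group, so omitting it costs only a constant.
\end{proof}

Now let $1\neq h\in H$. Write $h=\iota_{v_1}(p_1)\cdots\iota_{v_k}(p_k)$ with $p_i\in P_{v_i}$ and $k$ minimal. Then $v_i\neq v_{i+1}$. Let $e_i$ be the edge joining $v_i$ and $v_{i+1}$, or the empty edge if there is none. Let $e_0$ and $e_k$ be empty. We have $p_i\notin P_{e_{i-1}}P_{e_i}$, since otherwise $p_i$ could be absorbed by its neighbours.

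Let $\delta_i$ be the shadow of $p_i$. Put $u_k=1$. Going from right to left, choose $u_{i-1}\in E_{e_{i-1}}\cap\G^0$ so that
\[\gamma_i=u_{i-1}^{-1}\delta_iu_i\in\G_{v_i}\]
is as short as possible. By Lemma~\ref{lem:long} we have $|\gamma_i|>d$.

We claim that $|\gamma_i\gamma_{i+1}|\geq|\gamma_i|+|\gamma_{i+1}|-\kappa$, for a constant $\kappa$ independent of $d$ and $m$. Indeed, suppose that geodesics from $1$ to $\gamma_i^{-1}$ and to $\gamma_{i+1}$ fellow-travel up to time $t$. The point reached at time $t$ is uniformly close to both quasiconvex subgroups $\G_{v_i}$ and $\G_{v_{i+1}}$. So it is uniformly close to their intersection $E_{e_i}$, and hence to $E_{e_i}\cap\G^0$. The minimality of $\gamma_{i+1}$ then bounds $t$, which proves the claim.

Let $g_i$ be the matrix of $\iota_{v_i}(p_i)$. Put $z_i=\vartheta_{e_i}(u_i)$ and
\[M_i=z_{i-1}^{-1}\,\rho(u_{i-1})^{-1}\,g_i\,\rho(u_i)\,z_i.\]
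The product $M_1\cdots M_k$ telescopes to the matrix of $h$. Each $M_i$ preserves $B_{v_i}$ and $B_{v_i}^\perp$. On $B_{v_i}$ it agrees with $\rho(\gamma_i)$. On $B_{v_i}^\perp$ it agrees with $z_{i-1}^{-1}\tau_{v_i}(p_i)z_i$, while $\rho(\gamma_i)$ acts there through a fixed finite group. Lemma~\ref{lem:gauge} gives
\[\|M_i-\rho(\gamma_i)\|\leq C\,2^{\lambda|\gamma_i|},\]
with $C$ independent of $d$ and $m$.

Take $d$ as given by Lemma~\ref{lem:pingpong} for these $\kappa$ and $C$. Then take $m$ so large that \eqref{eq:far} and Lemma~\ref{lem:gauge} hold. By Lemma~\ref{lem:pingpong} the matrix of $h$ is not the identity. This completes the proof of Proposition~\ref{prop:main} and of Theorem~\ref{thm:kernel}.\qed

\section{Proof of Theorem~\ref{thm:growth}}

In this section $C$ and $c$ denote positive constants independent of $k$. For profinite groups, $s_k$ counts open subgroups.

The \emph{rank} of a finite or profinite group is the least $r$ such that every closed subgroup is $r$-generated. It is subadditive in extensions. By \cite{Gu89,Luc89}, the rank of a finite group exceeds the largest rank of its Sylow subgroups by at most one. Hence $\SL_n(\Z_p)$ has rank bounded in terms of $n$, and $\PSL_3(p^a)$ has rank at most $Ca$.

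\subsection{Subgroups of products}

\begin{lemma}\label{lem:product}
Let $U$ be an open subgroup of index at most $k$ in a countable product $\prod S_\alpha$ of non-trivial perfect profinite groups. Let $\mu_\alpha$ be the least index of a proper open subgroup of $S_\alpha$, and let $I(U)=\{\alpha\mid S_\alpha\not\subset U\}$. Then
\[\prod_{\alpha\in I(U)}\mu_\alpha\leq k^2.\]
Moreover, for each $\sigma>0$ at most $k^{2\sigma}\exp(\sum_\alpha\mu_\alpha^{-\sigma})$ sets of indices satisfy this inequality.
\end{lemma}

\begin{proof}
We may discard the factors contained in $U$ and order the finitely many others. Let $V_\alpha$ and $V_\alpha'$ be the projections to $S_\alpha$ of $U\cap\prod_{\beta\leq\alpha}S_\beta$ and of $U\cap\prod_{\beta\geq\alpha}S_\beta$. The index of $U$ equals $\prod|S_\alpha:V_\alpha|$, and it also equals $\prod|S_\alpha:V'_\alpha|$. Since $[V_\alpha,V_\alpha']\subset U$, at least one of $V_\alpha,V_\alpha'$ is proper. This gives the inequality. The number of sets is at most $k^{2\sigma}\prod_\alpha(1+\mu_\alpha^{-\sigma})$.
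\end{proof}

\begin{lemma}\label{lem:factor}
For $n\geq 3$, every profinite group $K$ and all large $k$,
\[s_k(K)\,\leq\, s_k(\SL_n(\what\Z)\times K)\,\leq\, k^{C\log k/\log\log k}\,s_k(K).\]
\end{lemma}

\begin{proof}
The first inequality is clear. The group $\SL_n(\Z_p)$ is perfect and generated by pro-$p$ subgroups, so its proper open subgroups have index at least $p$. By Lemma~\ref{lem:product}, a subgroup of index at most $k$ in $\SL_n(\what\Z)$ contains all but $C\log k/\log\log k$ of the factors $\SL_n(\Z_p)$. The product of the factors it contains is a quotient of $\SL_n(\what\Z)$, and the others have bounded rank. So the subgroup has at most $C\log k/\log\log k$ generators.

A subgroup $U$ of index at most $k$ in $\SL_n(\what\Z)\times K$ is determined by its projection to $\SL_n(\what\Z)$, by $U\cap K$, and by one coset of $U\cap K$ in $K$ for each generator of the projection. The second inequality now follows from the growth type of $\SL_n(\Z)$ \cite{Lu95}.
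\end{proof}

\begin{lemma}\label{lem:alt}
Let $j\geq 9$ and $u\geq 2$. Then $\Alt(j)$ has at most $u^{C\log u}$ subgroups of index at most $u$, and each of them has at most $C\log u$ generators.
\end{lemma}

\begin{proof}
Every subgroup of $\Sym(t)$ is $t$-generated, and there are at most $2^{Ct^2}$ subgroups \cite{Py93}. This settles the case $u\geq\frac12\binom{j}{\lfloor j/2\rfloor}$.

In the remaining case, by \cite[Theorem~5.2A]{DM96}, the subgroup lies between the pointwise and the setwise stabilizer of a set of size $t<j/2$. Then $2^t\leq\binom jt\leq u$, and the subgroup is determined by this set and a subgroup of $\Sym(t)$. Both bounds follow.
\end{proof}

\subsection{Recursively presented groups of given growth}
By Theorem~\ref{thm:kernel} and Lemma~\ref{lem:factor}, Theorem~\ref{thm:growth} reduces to the following statement.

\begin{proposition}\label{prop:lambda}
For $g$ as in Theorem~\ref{thm:growth} there is a finitely generated group with solvable word problem and growth type $k^{g(k)}$.
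\end{proposition}

This is an effective form of the results of Segal and Pyber in the range we need. We give a direct proof using diagonal products, in the tradition of B.~H.~Neumann~\cite{Ne37} and Pyber~\cite{Py04}. Let $\ell_i$ be the $i$-th prime.

\begin{lemma}\label{lem:neumann}
Let $\Pi$ be a finitely generated perfect group with solvable word problem, and let $\Pi\to T_i$ be a computable sequence of epimorphisms onto finite groups. Then there is a finitely generated group $\Lambda$ with solvable word problem such that
\[\what\Lambda\,\cong\, N\rtimes\what\Z,\qquad N=\prod_iT_i^{\ell_i},\]
where the generator of $\what\Z$ permutes the $\ell_i$ copies of $T_i$ cyclically.
\end{lemma}

\begin{proof}
Let $\Lambda\subset(\Pi\wr\Z)\times\prod_i(T_i\wr\Z/\ell_i)$ be generated by the diagonal shift $t$ and the diagonal copy of $\Pi$ at position $0$. A word of length $l$ which is trivial in $\Pi\wr\Z$ is trivial in all factors with $\ell_i>2l$. So the word problem is solvable, and the kernel of $\Lambda\to\Pi\wr\Z$ lies in $\bigoplus T_i^{\ell_i}$. It equals this sum, because $[\Pi,t^{\ell_i}\Pi t^{-\ell_i}]$ is the copy of $T_i$ at position $0$.

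If $T_i^{\ell_i}$ survives in a finite quotient of $\Lambda$, then that quotient contains $\ell_i$ commuting non-abelian subgroups, so it has order at least $2^{\ell_i}$. Thus every finite quotient factors through a group
\[\Big(\bigoplus_\Z\Pi\times\prod_{i\leq i_0}T_i^{\ell_i}\Big)\rtimes\Z.\]
In a finite quotient of this group the image of $\Pi$ commutes with itself, so it is trivial. The lemma follows.
\end{proof}

A subgroup $U$ of $N\rtimes\what\Z$ is determined by $U\cap N$, its image in $\what\Z$, and one coset of $U\cap N$. So, up to a factor $k^2$, an upper bound for $s_k(\Lambda)$ only requires counting the groups $U\cap N$.

\begin{proof}[Proof of Proposition~\ref{prop:lambda}]
If $\liminf g(k)/k>0$, we take the free group of rank two. Two cases remain.

\emph{Case 1: $\liminf g(k)/\log k=0$.} Call $k'$ a \emph{record} if $g(k)/\log k\geq g(k')/\log k'$ for all $2\leq k\leq k'$. There are infinitely many records, they can be recognized, and the ratio tends to $0$ along them.

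Choose computably records $k_1<k_2<\cdots$ as follows. We require that $t_i=g(k_i)$ is at least $64\ell_i$ and $2t_{i-1}$. We also require that the least prime $p_i$ with $p_i^{t_i}\geq k_i$ exceeds $\ell_i$ and $p_{i-1}$. By Bertrand's postulate,
\[\log k_i\,\leq\, t_i\log p_i\,\leq\, 2\log k_i.\]
Put $a_i=\lfloor t_i/(32\ell_i)\rfloor$ and $T_i=\PSL_3(p_i^{a_i})$. Apply Lemma~\ref{lem:neumann} with $\Pi$ the group generated by the elementary $3\times 3$ matrices over $\Z[x]$.

The quotient $T_i\wr\Z/\ell_i$ of $\Lambda$ has order at most $k_i$, and it contains $(\Z/p_i)^{a_i\ell_i}$. Hence
\[s_{k_i}(\Lambda)\,\geq\, p_i^{\lfloor(a_i\ell_i)^2/4\rfloor}\,\geq\, k_i^{c\,g(k_i)}.\]

For the upper bound, let $U\subset N$ have index at most $k$, and let $I(U)$ contain $\nu_i$ copies of $T_i$. Proper subgroups of $T_i$ have index at least $p_i^{a_i}\geq|T_i|^{1/8}$. By Lemma~\ref{lem:product} we have $\sum\nu_ia_i\log p_i\leq 2\log k$. Taking $\sigma=3$ there, we find at most $Ck^6$ possibilities for $I(U)$.

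The indices with $k_i\leq k$ contribute at most $\sum_{k_i\leq k} t_i\leq 2g(k)$ to $\sum\nu_ia_i$. If $k_i>k$, then $1/\log p_i\leq g(k)/\log k$ because $k_i$ is a record. So these indices also contribute at most $2g(k)$. The product of the factors in $I(U)$ thus has order at most $k^{16}$ and rank at most $Cg(k)$. It has at most $k^{Cg(k)}$ subgroups, as required.

\emph{Case 2: $\liminf g(k)/\log k>0$ and $\liminf g(k)/k=0$.} Let $\Pi$ be the free product of the $(2,3,7)$ triangle group and $\Alt(5)$. The triangle group is perfect, and it maps onto $\Alt(j)$ for $j\geq 168$ \cite{Co80}. The extensions to $\Pi$ of one such epimorphism have distinct kernels. So $\Pi$ maps onto $\Alt(j)^M$ whenever $M\leq|\Hom(\Alt(5),\Alt(j))|$. Counting free actions shows that this number is at least $\sqrt{j!}$ for large multiples $j$ of $60$.

Since $g$ is non-decreasing and $\liminf g(k)/k=0$, we can computably choose multiples $j_1<j_2<\cdots$ of $60$, with $j_i\geq\max(\ell_i,180)$, such that $\Pi$ maps onto
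\[T_i=\Alt(j_i)^{M_i},\qquad\text{where } k_i=\ell_ij_i\text{ and }M_i=k_i^{g(k_i)}.\]
Apply Lemma~\ref{lem:neumann}. The group $\Lambda$ has $M_i$ transitive actions of degree $k_i$ with distinct kernels. So $s_{k_i}(\Lambda)\geq k_i^{g(k_i)}$.

For the upper bound, let $U\subset N\rtimes\what\Z$ have index at most $k$. If $T_i^{\ell_i}$ acts non-trivially on the cosets of $U$, then a copy of $\Alt(j_i)^{\ell_i}$ acts faithfully. This copy contains $(\Z/3)^{k_i/3}$, so $k_i\leq k$. For such $i$ the number of simple factors of $T_i^{\ell_i}$ is $\ell_iM_i\leq j_i^{2g(k)+1}$. Apply Lemma~\ref{lem:product} to these simple factors with $\sigma=2g(k)+3$. It leaves at most $k^{Cg(k)}$ possibilities for $I=I(U\cap N)$, and it gives $|I|\leq\log k$.

Fix $I$. The group $U\cap N$ is determined by the groups $V_\alpha$ from the proof of Lemma~\ref{lem:product}, together with one of at most $k$ cosets for each generator of each $V_\alpha$. The indices of the $V_\alpha$ have product at most $k$, so there are at most $k^{|I|}$ choices for these indices. By Lemma~\ref{lem:alt} there are then at most $k^{C\log k}$ choices for the $V_\alpha$, and they have at most $C\log k$ generators in total. Altogether
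\[s_k(\Lambda)\,\leq\, k^{Cg(k)+C\log k}.\]
Since $g(k)\geq c\log k$, this completes the proof of Proposition~\ref{prop:lambda} and of Theorem~\ref{thm:growth}.
\end{proof}

\begin{thebibliography}{GGKW17}

\bibitem[Ag13]{Ag13} I. Agol, {\em The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013), 1045--1087.

\bibitem[BL00]{BL00} H. Bass and A. Lubotzky, {\em Nonarithmetic superrigid groups: counterexamples to Platonov's conjecture}, Ann. of Math. 151 (2000), 1151--1173.

\bibitem[BMS67]{BMS67} H. Bass, J. Milnor and J.-P. Serre, {\em Solution of the congruence subgroup problem for $\SL_n$ $(n\geq 3)$ and $\mathrm{Sp}_{2n}$ $(n\geq 2)$}, Publ. Math. IH\'ES 33 (1967), 59--137.

\bibitem[BDH80]{BDH80} G. Baumslag, E. Dyer and A. Heller, {\em The topology of discrete groups}, J. Pure Appl. Algebra 16 (1980), 1--47.

\bibitem[BPS19]{BPS19} J. Bochi, R. Potrie and A. Sambarino, {\em Anosov representations and dominated splittings}, J. Eur. Math. Soc. 21 (2019), 3343--3414.

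\bibitem[BF17]{BF17} M. Boileau and S. Friedl, {\em Grothendieck rigidity of 3-manifold groups}, arXiv preprint (2017).

\bibitem[BHC62]{BHC62} A. Borel and Harish-Chandra, {\em Arithmetic subgroups of algebraic groups}, Ann. of Math. 75 (1962), 485--535.

\bibitem[Br98]{Br98} M. Bridson, {\em Controlled embeddings into groups that have no non-trivial finite quotients}, Geom. Topol. Monogr. 1 (1998), 99--116.

\bibitem[Br24]{Br24} M. Bridson, {\em Profinite completions of free-by-free groups contain everything}, Q. J. Math. 75 (2024).

\bibitem[BG04]{BG04} M. Bridson and F. Grunewald, {\em Grothendieck's problems concerning profinite completions and representations of groups}, Ann. of Math. 160 (2004), 359--373.

\bibitem[Co80]{Co80} M. Conder, {\em Generators for alternating and symmetric groups}, J. London Math. Soc. 22 (1980), 75--86.

\bibitem[DM96]{DM96} J. Dixon and B. Mortimer, {\em Permutation groups}, Springer, 1996.

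\bibitem[DFWZ]{DFWZ} S. Douba, B. Fl\'echelles, T. Weisman and F. Zhu, {\em Cubulated hyperbolic groups admit Anosov representations}, arXiv:2309.03695.

\bibitem[GGKW17]{GGKW17} F. Gu\'eritaud, O. Guichard, F. Kassel and A. Wienhard, {\em Anosov representations and proper actions}, Geom. Topol. 21 (2017), 485--584.

\bibitem[Gu89]{Gu89} R. Guralnick, {\em On the number of generators of a finite group}, Arch. Math. 53 (1989), 521--523.

\bibitem[HW08]{HW08} F. Haglund and D. Wise, {\em Special cube complexes}, Geom. Funct. Anal. 17 (2008), 1551--1620.

\bibitem[Hi51]{Hi51} G. Higman, {\em A finitely generated infinite simple group}, J. London Math. Soc. 26 (1951), 61--64.

\bibitem[Lu95]{Lu95} A. Lubotzky, {\em Subgroup growth and congruence subgroups}, Invent. Math. 119 (1995), 267--295.

\bibitem[LS03]{LS03} A. Lubotzky and D. Segal, {\em Subgroup growth}, Progress in Mathematics 212, Birkh\"auser, 2003.

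\bibitem[Luc89]{Luc89} A. Lucchini, {\em A bound on the number of generators of a finite group}, Arch. Math. 53 (1989), 313--317.

\bibitem[LS77]{LS77} R. Lyndon and P. Schupp, {\em Combinatorial group theory}, Springer, 1977.

\bibitem[MS17]{MS17} A. Martin and M. Steenbock, {\em A combination theorem for cubulation in small cancellation theory over free products}, Ann. Inst. Fourier 67 (2017), arXiv:1409.3678.

\bibitem[Mi71]{Mi71} J. Milnor, {\em Introduction to algebraic $K$-theory}, Ann. of Math. Studies 72, Princeton University Press, 1971.

\bibitem[Mi06]{Mi06} A. Minasyan, {\em Separable subsets of GFERF negatively curved groups}, J. Algebra 304 (2006), 1090--1100.

\bibitem[Ne37]{Ne37} B. H. Neumann, {\em Some remarks on infinite groups}, J. London Math. Soc. 12 (1937), 120--127.

\bibitem[NN59]{NN59} B. H. Neumann and H. Neumann, {\em Embedding theorems for groups}, J. London Math. Soc. 34 (1959), 465--479.

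\bibitem[Ol97]{Ol97} A. Yu. Ol'shanskii, {\em On subgroup distortion in finitely presented groups}, Sb. Math. 188 (1997), 1617--1664.

\bibitem[PT86]{PT86} V. Platonov and O. Tavgen', {\em On the Grothendieck problem of profinite completions of groups}, Dokl. Akad. Nauk SSSR 288 (1986), 1054--1058.

\bibitem[Py93]{Py93} L. Pyber, {\em Enumerating finite groups of given order}, Ann. of Math. 137 (1993), 203--220.

\bibitem[Py04]{Py04} L. Pyber, {\em Groups of intermediate subgroup growth and a problem of Grothendieck}, Duke Math. J. 121 (2004), 169--188.

\bibitem[Ri82]{Ri82} E. Rips, {\em Subgroups of small cancellation groups}, Bull. London Math. Soc. 14 (1982), 45--47.

\bibitem[Se01]{Se01} D. Segal, {\em The finite images of finitely generated groups}, Proc. London Math. Soc. 82 (2001), 597--613.

\bibitem[Wi98]{Wi98} D. Wise, {\em Incoherent negatively curved groups}, Proc. Amer. Math. Soc. 126 (1998), 957--964.

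\end{thebibliography}
\end{document}
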